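\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmMain}{Theorem \ref{th:main}}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\pts}{\mathcal P}
\newcommand{\lines}{\mathcal L}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Distinct distances in the complex plane\\ via linear algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short, self-contained proof of the theorem of Sheffer and Zahl that
$n$ points in $\CC^2$, not all on one line of slope $\pm i$, determine
$\Omega(n^{1-\eps})$ complex distances. The proof yields $\Omega(n/\log^2 n)$
distances, and for points in $\RR^2$ it recovers the Guth--Katz bound. A Gram
matrix takes the place of polynomial partitioning, and a determinant takes the
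place of ruled surface theory.
\end{abstract}

\section{Introduction}

The distinct distances problem of Erd\H os \cite{Erdos} asks for the least
number of distances spanned by $n$ points in the plane. A square grid spans
$O(n/\sqrt{\log n})$ distances, and Guth and Katz \cite{GK} showed that no set
does much better.

\begin{theorem}[Guth--Katz]\label{th:GK}
The number of distances spanned by $n\ge2$ points of $\RR^2$ is
$\Omega(n/\log n)$.
\end{theorem}

This paper concerns the same question in $\CC^2$. For $p,q\in\CC^2$ and
$\pts\subset\CC^2$, put
\[
\Delta(p,q)=(p_x-q_x)^2+(p_y-q_y)^2,\qquad
\Delta(\pts)=\{\Delta(p,q)\colon p,q\in\pts,\ p\ne q\}.
\]
We work throughout in the coordinates $u_p=p_x+ip_y$ and $v_p=p_x-ip_y$, in which
\begin{equation}\label{eq:uv}
\Delta(p,q)=(u_p-u_q)(v_p-v_q).
\end{equation}
The lines on which $u$ or $v$ is constant are the \emph{isotropic} lines, that
is, the lines of slope $\pm i$. All distances along such a line are zero.
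Sheffer and Zahl \cite{SZ} proved that every set of $n$ points that does not lie
on an isotropic line has $|\Delta(\pts)|\ge c_\eps n^{1-\eps}$, for every
$\eps>0$. We give an elementary proof of their theorem, in a somewhat stronger
form. Call a line on which $v$ is constant a \emph{row}, and call a finite set
\emph{uniform} if all the rows that meet it contain equally many of its points.

\begin{theorem}\label{th:main}
Suppose that $\pts\subset\CC^2$ has $n$ points and lies on no isotropic line.
Then $|\Delta(\pts)|=\Omega(n/\log^2 n)$. If $\pts$ is uniform, then
$|\Delta(\pts)|=\Omega(n/\log n)$.
\end{theorem}

All implicit constants are absolute, so the first bound implies the theorem of
Sheffer and Zahl. An isotropic line contains at most one point of $\RR^2$, so
the second bound implies Theorem \ref{th:GK}.

The proof in \cite{SZ} builds on Guth's induction \cite{Guth}. It partitions
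$\RR^6$ by a polynomial and then studies the complex lines that lie in a real
hypersurface. A second proof was found by Pham, Shen, Tran, and Xue \cite{PSTX},
following Lewko's Szemer\'edi--Trotter theorem over arbitrary fields
\cite{Lewko}. They obtain $\Omega(n/\log n)$ distances for all sets as in
Theorem \ref{th:main}, and their method also works in positive characteristic.
Their main tool is an algebraic decomposition of point-line incidences in three
dimensions (see also \cite{TwoPage}). An earlier version \cite{PSTX1} gave
$\Omega(n/\log^2n)$, using interpolation with multiplicities in five variables,
the joints theorem, Lewko's theorem, and Koll\'ar's results on lines in surfaces
\cite{Kollar}.

For sets that are not uniform, our bound is weaker than that of \cite{PSTX} by a
logarithm, and we do not reprove the incidence theorems of \cite{SZ,PSTX} for
general sets of lines. What we gain is simplicity. We use no incidence theorem,
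no real algebraic geometry, no ruled surfaces, and no induction, and we never
need to treat planes or quadrics separately. The references below are given for
credit only, and no result from them is used in the proof.

\subsection{From distances to rich points}

As in the work of Elekes and Sharir \cite{ES} and of Guth and Katz, each pair of
points $a,c\in\CC^2$ gives rise to a line in $\CC^3$. We take
\begin{equation}\label{eq:line}
\ell_{a,c}=\{(v_c+zu_a,\ v_a+zu_c,\ z)\colon z\in\CC\},\qquad
\lines(\pts)=\{\ell_{a,c}\colon a,c\in\pts\}.
\end{equation}
The line determines $u_a,v_a,u_c,v_c$, so $|\lines(\pts)|=|\pts|^2$. The points
of $\ell_{a,c}$ with $z\neq0$ encode the orientation-reversing isometries that
send $a$ to $c$. A reflected family of lines, combined with a selection of
isotropic lines that carry comparably many points, is also used in \cite{PSTX1}.

For a set of lines $\lines$, let $\pts_r(\lines)$ be the set of \emph{$r$-rich}
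points, meaning those on at least $r$ lines of $\lines$. Let $I(X,\lines)$ be the
number of pairs $(p,\ell)\in X\times\lines$ with $p\in\ell$, and let $Z(f)$ be
the zero set of a polynomial $f$. Theorem \ref{th:main} follows by standard
arguments from the next estimate.

\begin{theorem}\label{th:rich}
If $\pts\subset\CC^2$ is a uniform set of $n$ points and $2\le r\le n$, then
\[
|\pts_r(\lines(\pts))|=O(n^3r^{-2}).
\]
\end{theorem}

\subsection{Rich points off and on a surface}

Like Guth and Katz, we place most of the rich points on a surface of low degree
and then count the rich points on that surface. We do both steps differently.
The first step applies to arbitrary lines.

\begin{proposition}\label{pr:off}
Let $\lines$ be a set of $N$ lines in $\CC^3$, and let $2\le r\le N^{1/2}$. Some
nonzero polynomial of degree at most $6N^{1/2}/r$ vanishes at all but
$O(N^{3/2}r^{-2})$ points of $\pts_r(\lines)$.
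\end{proposition}

Over $\RR$ this is a consequence of polynomial partitioning, and Katz
\cite{Katz} asked for an argument of this kind over $\CC$. Instead of dividing
the points into cells, we attach a unit vector $w_p$ to each point $p$. The
number $|\langle w_p,w_q\rangle|^2$ then plays the role of the indicator that
$p$ and $q$ share a cell.

The vectors are put in the radial isotropic position of Barthe \cite{Barthe} and
Forster \cite{Forster}, which we reach by minimizing a norm in the manner of
Kempf and Ness \cite{KN}. Rescaling vectors and then comparing the rank of a Gram
matrix with its entries is the method behind the Sylvester--Gallai theorems in
\cite{BDWY,DSW,DH}. A similar argument for hyperplane arrangements appears in
\cite{dBP}. Our addition is to apply this method to polynomials of high degree,
where it gives the same count as a cell decomposition.

The second step uses the special form of the lines \eqref{eq:line}.

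\begin{proposition}\label{pr:on}
Let $\pts\subset\CC^2$ be a uniform set of $n$ points, and let
$f\in\CC[x,y,z]$ be nonzero of degree at most $D$. Every finite set
$X\subset Z(f)$ satisfies
\[
I(X,\lines(\pts))\le |X|+5Dn^2 .
\]
\end{proposition}

The key observation is that the lines of $\lines(\pts)$ cross the plane $z=0$ in
a Cartesian product. This shows that a certain interpolation determinant is not
identically zero, and each intersection of lines uses up one of its roots. The
count is an elementary relative of Koll\'ar's use of the arithmetic genus
\cite{Kollar}.

\subsection{Structure of the paper}

Propositions \ref{pr:off} and \ref{pr:on} are proved in Sections \ref{sec:off}
and \ref{sec:on}, which are independent of each other. Section \ref{sec:dist}
deduces Theorems \ref{th:rich} and \ref{th:main}.

\section{A substitute for polynomial partitioning in $\CC^3$}\label{sec:off}

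Fix an integer $D\ge1$ and put $M=\binom{D+3}{3}$. For $p\in\CC^3$, let
$\nu(p)\in\CC^M$ list the values at $p$ of the monomials of degree at most $D$.
We call a set of $M$ points a \emph{$D$-basis} if their vectors $\nu(p)$ form a
basis of $\CC^M$. We need two facts about $\nu$.
\begin{itemize}
\item If a set contains no $D$-basis, then its vectors $\nu(p)$ lie in a
hyperplane through the origin. Hence a nonzero polynomial of degree at most $D$
vanishes on the set.
\item Along a line, $\nu$ is a polynomial of degree at most $D$ in the
parameter. Hence the vectors $\nu(p)$ of collinear points span a space of
dimension at most $D+1$.
\end{itemize}

\subsection{Balancing the vectors}

We give $\CC^M$ its standard Hermitian inner product.

\begin{lemma}\label{le:balance}
Let $X\subset\CC^3$ be a union of $t\ge1$ pairwise disjoint $D$-bases. There are
unit vectors $w_p\in\CC^M$, for $p\in X$, such that
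\begin{enumerate}
\item[(a)] for every line $\ell$, the vectors $w_p$ with $p\in X\cap\ell$ span a
space of dimension at most $D+1$;
\item[(b)] $\sum_{p\in X}w_pw_p^*=t\cdot\mathrm{Id}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Denote the bases by $B_1,\dots,B_t$. Consider all families $(w_p)_{p\in X}$ of
vectors in $\CC^M$, of any lengths, that satisfy (a) and
\begin{equation}\label{eq:det}
\prod_{j=1}^t\big|\det(w_p)_{p\in B_j}\big|=1 .
\end{equation}
A suitable constant multiple of $(\nu(p))_{p\in X}$ is such a family. Condition
(a) says that certain minors vanish, so these families form a closed set. We may
therefore choose one that minimizes $\sum_p\|w_p\|^2$. By \eqref{eq:det}, its
vectors are nonzero and the matrix $A=\sum_pw_pw_p^*$ is positive definite.

Let $\rho$ be the geometric mean of the lengths $\|w_p\|$. Rescaling every
vector to length $\rho$ preserves (a) and \eqref{eq:det}, so minimality gives
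$\sum_p\|w_p\|^2\le|X|\rho^2$. By the equality case of the AM--GM inequality,
all the lengths equal $\rho$.

The matrix $T=(\det A)^{1/(2M)}A^{-1/2}$ has determinant $1$, so applying it to
every vector also preserves (a) and \eqref{eq:det}. Minimality gives
\[
\tr A=\sum_p\|w_p\|^2\le\sum_p\|Tw_p\|^2=\tr(TAT^*)=M(\det A)^{1/M}.
\]
By the equality case of AM--GM again, all the eigenvalues of $A$ are equal.

Now divide every vector by $\rho$. The vectors become unit vectors, and $A$
becomes a scalar matrix of trace $|X|=tM$. This is (b).
\end{proof}

\begin{lemma}\label{le:cell}
Let $X\subset\CC^3$ be a union of $t\ge1$ pairwise disjoint $D$-bases, and let
$\lines$ be a set of $N$ lines. Then
\[
I(X,\lines)\le(D+1)N+(t-1)|X|.
\]
\end{lemma}

\begin{proof}
Take the vectors from Lemma \ref{le:balance}. By (b), every $q\in X$ satisfies
$\sum_{p\in X}|\langle w_p,w_q\rangle|^2=t$. Summing over ordered pairs of
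distinct points, we get
\begin{equation}\label{eq:total}
\sum_{p\ne q}|\langle w_p,w_q\rangle|^2=(t-1)|X|.
\end{equation}

Let $\ell$ be a line that contains $k$ points of $X$. The Gram matrix of their
vectors is Hermitian with trace $k$, and by (a) it has at most $D+1$ nonzero
eigenvalues $\mu_j$. The squared moduli of its entries add up to
\[
\sum_j\mu_j^2\ \ge\ \sum_j(2\mu_j-1)\ \ge\ 2k-(D+1).
\]
The diagonal entries account for $k$ of this, so
\[
\sum_{\substack{p,q\in X\cap\ell\\ p\ne q}}|\langle w_p,w_q\rangle|^2
\ \ge\ |X\cap\ell|-(D+1).
\]
Add these inequalities over $\ell\in\lines$. Two distinct points lie on only one
line, so the left sides add up to at most the sum in \eqref{eq:total}.
\end{proof}

\subsection{Proof of Proposition \ref{pr:off}}

\begin{proof}
Put $D=\lfloor 6N^{1/2}/r\rfloor$ and $t=\lfloor r/2\rfloor$, so that
$r/3\le t\le r/2$. Suppose that $\pts_r(\lines)$ contains $t$ disjoint
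$D$-bases, and let $X$ be their union. Since $I(X,\lines)\ge r|X|$, Lemma
\ref{le:cell} gives
\[
(D+1)N\ \ge\ \frac r2\,|X|\ =\ \frac r2\,tM\ \ge\ \frac{r^2}{36}(D+1)(D+2)(D+3).
\]
This is impossible, because $D+2>6N^{1/2}/r$.

A maximal collection of disjoint $D$-bases in $\pts_r(\lines)$ thus has fewer
than $t$ members. They cover fewer than $tM=O(rD^3)=O(N^{3/2}r^{-2})$ points.
The remaining points of $\pts_r(\lines)$ contain no $D$-basis, so a nonzero
polynomial of degree at most $D$ vanishes on them.
\end{proof}

\section{Incidences inside a surface}\label{sec:on}

In this section $\pts\subset\CC^2$ is a uniform set of $n$ points, and
$K=\CC(z)$ is the field of rational functions in $z$. We view the line
$\ell_{a,c}$ as the point $(v_c+zu_a,\ v_a+zu_c)$ of $K^2$. A polynomial
$g\in\CC[x,y,z]\subset K[x,y]$ vanishes on the line exactly when it vanishes at
this point.

\subsection{An interpolation determinant}

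Let $W$ be the $n^2\times n^2$ matrix that evaluates the monomials $x^iy^j$,
with $0\le i,j<n$, at the points of $K^2$ given by $\lines(\pts)$. Its rows are
indexed by the lines, and the row of $\ell_{a,c}$ has the entries
\[
(v_c+zu_a)^i\,(v_a+zu_c)^j,\qquad 0\le i,j<n.
\]
These are polynomials in $z$ of degree less than $2n$.

\begin{lemma}\label{le:invertible}
The matrix $W$ is invertible over $K$.
\end{lemma}

If $v$ is injective on $\pts$, as it is for $\pts\subset\RR^2$, the lemma is
immediate: setting $z=0$ turns $W$ into a Kronecker product of two invertible
Vandermonde matrices. The general case is the same argument with multiplicities.

\begin{proof}
Suppose not. Clearing denominators in a linear relation among the columns gives
a nonzero $g\in\CC[x,y,z]$ that vanishes on every line of $\lines(\pts)$ and has
degree less than $n$ in each of $x$ and $y$. After dividing by a power of $z$,
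we may assume that $g_0(x,y)=g(x,y,0)$ is nonzero.

Let $V=\{v_p\colon p\in\pts\}$, and for $\alpha\in V$ let
$U_\alpha=\{u_p\colon p\in\pts,\ v_p=\alpha\}$. Since $\pts$ is uniform, all the
sets $U_\alpha$ have the same size $k$, and $k|V|=n$. Fix $\alpha,\beta\in V$.
The lines $\ell_{a,c}$ with $v_c=\alpha$ and $v_a=\beta$ form the $k\times k$
grid $(\alpha+zU_\beta)\times(\beta+zU_\alpha)$ in $K^2$. On this grid $g$
vanishes, and so do
\[
F=\prod_{s\in U_\beta}(x-\alpha-zs)\qquad\text{and}\qquad
G=\prod_{s\in U_\alpha}(y-\beta-zs).
\]
Now $F\in\CC[x,z]$ is monic in $x$ and $G\in\CC[y,z]$ is monic in $y$. Division
with remainder gives $g=AF+BG+R$, where $A,B,R\in\CC[x,y,z]$ and $R$ has degree
less than $k$ in each of $x$ and $y$. Since $R$ vanishes on a $k\times k$ grid,
it is zero. Setting $z=0$ shows that $g_0$ lies in the ideal generated by
$(x-\alpha)^k$ and $(y-\beta)^k$. Therefore
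\[
\partial_x^i\partial_y^j\,g_0(\alpha,\beta)=0\qquad
\text{for all }\alpha,\beta\in V\text{ and }0\le i,j<k.
\]

For $\beta\in V$ and $j<k$, the polynomial $x\mapsto\partial_y^jg_0(x,\beta)$
has degree less than $n=k|V|$ and vanishes to order at least $k$ at every point
of $V$. So it is zero. Hence, for every $x\in\CC$, the polynomial
$y\mapsto g_0(x,y)$ vanishes to order at least $k$ at every point of $V$, and it
is zero for the same reason. This contradicts $g_0\ne0$.
\end{proof}

The next two lemmas use only that the rows of $W$ are linearly independent.

\begin{lemma}\label{le:roots}
For every $\lines'\subset\lines(\pts)$ and every finite $X\subset\CC^3$,
\[
I(X,\lines')\le|X|+2n|\lines'|.
\]
\end{lemma}

\begin{proof}
We may assume that $\lines'$ is nonempty and that every point of $X$ lies on a
line of $\lines'$. The rows of $W$ indexed by $\lines'$ are independent, so they
contain an $|\lines'|\times|\lines'|$ minor $h\in\CC[z]$ that is not zero. Its
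degree is at most $2n|\lines'|$.

Suppose that $p=(x_0,y_0,z_0)\in X$ lies on exactly $r_p$ lines of $\lines'$.
The rows of these lines agree at $z=z_0$. Subtracting one of them from the
others produces $r_p-1$ rows that are divisible by $z-z_0$. Each line meets the
plane $z=z_0$ only once, so different points in this plane involve disjoint sets
of rows. Thus $h$ vanishes at $z_0$ to order at least $\sum(r_p-1)$, where the
sum is over the points of $X$ in that plane. Summing over $z_0$ gives
$I(X,\lines')-|X|\le\deg h$.
\end{proof}

\begin{lemma}\label{le:few}
If $f\in\CC[x,y,z]$ is nonzero of degree at most $D$, then $Z(f)$ contains at
most $2nD$ lines of $\lines(\pts)$.
\end{lemma}

\begin{proof}
Let $\lines'$ be the set of these lines, and let $e\le D$ be the degree of $f$
as an element of $K[x,y]$. Write $E_m$ for the $K$-vector space of polynomials
in $K[x,y]$ of total degree less than $m$, with $E_m=\{0\}$ for $m\le0$. By
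Lemma \ref{le:invertible}, the evaluation map $E_{2n}\to K^{\lines'}$ is onto.
Its kernel contains $f\cdot E_{2n-e}$. There are at most $2n$ monomials of each
degree below $2n$, so
\[
|\lines'|\le\dim E_{2n}-\dim E_{2n-e}\le 2ne.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{pr:on}}

\begin{proof}
A line that is not contained in $Z(f)$ meets it in at most $D$ points, so such
lines contribute at most $Dn^2$ incidences with $X$. By Lemmas \ref{le:roots}
and \ref{le:few}, the lines contained in $Z(f)$ contribute at most
$|X|+2n\cdot2nD$.
\end{proof}

\section{Counting distances}\label{sec:dist}

\subsection{Rich points and quadruples}

\begin{proof}[Proof of Theorem \ref{th:rich}]
Proposition \ref{pr:off}, with $N=n^2$, gives a nonzero polynomial $f$ of degree
at most $6n/r$ such that only $O(n^3r^{-2})$ of the $r$-rich points lie outside
$Z(f)$. Let $X$ be the set of $r$-rich points in $Z(f)$. By Proposition
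\ref{pr:on} we have $r|X|\le|X|+30n^3/r$, and so $|X|\le60n^3r^{-2}$.
\end{proof}

The rest of the argument is the usual reduction from \cite{ES,GK}, with a little
care for zero distances as in \cite{RR,SZ}. Define
\[
Q(\pts)=\{(a,b,c,d)\in\pts^4\colon\Delta(a,b)=\Delta(c,d)\ne0\}.
\]

\begin{lemma}\label{le:energy}
If $\pts\subset\CC^2$ is a uniform set of $n\ge2$ points, then
$|Q(\pts)|=O(n^3\log n)$.
\end{lemma}

\begin{proof}
Let $(a,b,c,d)\in Q(\pts)$. By \eqref{eq:uv}, we can define a nonzero number
\[
z_0=-\frac{v_c-v_d}{u_a-u_b}=-\frac{v_a-v_b}{u_c-u_d}.
\]
Then $v_c+z_0u_a=v_d+z_0u_b$ and $v_a+z_0u_c=v_b+z_0u_d$, so $\ell_{a,c}$ and
$\ell_{b,d}$ meet in the plane $z=z_0$. These lines are distinct because
$a\ne b$, and they determine the quadruple. Hence $|Q(\pts)|$ is at most the
number of ordered pairs of distinct lines of $\lines(\pts)$ that meet at a point
with $z\ne0$.

A point $(x,y,z)$ with $z\ne0$ lies on at most $n$ of the lines, because for
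each $a$ the equations $v_c=x-zu_a$ and $u_c=(y-v_a)/z$ determine $c$. A point
on exactly $k$ lines accounts for $k(k-1)=\sum_{r=2}^k2(r-1)$ ordered pairs.
Theorem \ref{th:rich} now gives
\[
|Q(\pts)|\le\sum_{r=2}^n2(r-1)\,|\pts_r(\lines(\pts))|=O(n^3\log n).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

It remains to pass to a uniform subset and apply Cauchy--Schwarz.

\begin{thmMain}
Suppose that $\pts\subset\CC^2$ has $n$ points and lies on no isotropic line.
Then $|\Delta(\pts)|=\Omega(n/\log^2 n)$. If $\pts$ is uniform, then
$|\Delta(\pts)|=\Omega(n/\log n)$.
\end{thmMain}

\begin{proof}
The hypothesis forces $n\ge2$. Put $\delta=|\Delta(\pts)|$. Given an isotropic
line, choose a point $q\in\pts$ that is not on it. By \eqref{eq:uv}, the map
$p\mapsto\Delta(p,q)$ is injective on the line. Thus every isotropic line
contains at most $\delta$ points of $\pts$.

We claim that every uniform subset $\pts'\subset\pts$, with $m$ points say,
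satisfies
\begin{equation}\label{eq:claim}
\delta=\Omega(m/\log n).
\end{equation}
This is clear if $m\le4\delta$, so assume that $m>4\delta$. Each $a\in\pts'$
lies on two isotropic lines, so $\Delta(a,b)=0$ for at most $2\delta<m/2$ points
$b\in\pts'$. Hence at least $m^2/2$ ordered pairs of points of $\pts'$ have
nonzero distance, and these distances take at most $\delta$ values. By
Cauchy--Schwarz and Lemma \ref{le:energy},
\[
\frac{m^4}{4\delta}\le|Q(\pts')|=O(m^3\log m),
\]
which proves \eqref{eq:claim}. If $\pts$ is uniform, we take $\pts'=\pts$ and
are done.

In general, let $k_1\ge k_2\ge\cdots$ be the numbers of points of $\pts$ on the
rows that meet it, and choose $j$ so that $m=jk_j$ is largest. Taking $k_j$
points from each of the first $j$ rows gives a uniform subset with $m$ points.
There are at most $n$ rows in the list, so
\[
n=\sum_s k_s\le\sum_{s=1}^n\frac ms\le m(1+\log n).
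\]
Now \eqref{eq:claim} gives $\delta=\Omega(n/\log^2n)$.
\end{proof}

\end{document}
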